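# Optimal Convex Penalties for Constrained M-Estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Least squares over a convex class of functions can converge far more slowly than the best estimator. The known general remedies rely on nets, tests or nonconvex penalties. We prove that a convex penalty always suffices. For every bounded convex class, one such penalty attains the rate given by Le Cam's entropy equation up to a universal constant, with no regularity assumption on the entropy and also under misspecification. A convex sieve inside the class cannot replace the penalty: the best such sieve loses at most a logarithmic factor, and sometimes loses exactly that. The same argument disproves the mean-width form of the Milman–Szarek geometric lemma and gives its sharp replacement. Finally, we show that the improvement over plain least squares is out of reach for estimators that access the class only through a subexponential number of least-squares fits.

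## 1 Introduction

Royset and Wets [17] study M-estimators over classes defined by long lists of constraints. They establish existence and consistency, supply an algorithm, and postpone the question of rates. Many of their constraints are convex, including pointwise bounds, Lipschitz bounds, monotonicity, concavity, and the location of modes and level-sets. If the sieve and the penalty are convex too, then the least-squares fit is unique and depends on the data in a nonexpansive manner.

This article asks whether such an estimator can be rate-optimal whatever the convex constraints are, and whether a general-purpose algorithm can find it.

### 1.1 Setting and Challenges

We consider regression at fixed design points $x^1,\dots,x^n$. A function is identified with the vector $n^{-1/2}(f(x^1),\dots,f(x^n))$, so the data take the form
$$Y=f^0+\sigma\xi\in\mathbb R^N,\qquad \xi\sim N(0,I).$$
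Unit-variance errors correspond to $N=n$ and $\sigma=n^{-1/2}$. We leave $N$ and $\sigma$ free, which also covers the Gaussian sequence model. The estimators of interest are
$$\hat f=\operatorname*{argmin}_{f}\ \tfrac12|Y-f|^2+\pi(f),\tag{1}$$
where $|\cdot|$ is the Euclidean norm and $\pi$ is convex. The domain of $\pi$ acts as a sieve.

Let $H(F,\varepsilon)$ be the logarithm of the least number of closed $\varepsilon$-balls, centered in a class $F$, that cover $F$. The classical benchmark [1, 11, 19] is the rate given by Le Cam's equation,
$$\rho(F,\sigma)=\inf_{\varepsilon>0}\ \big\{\varepsilon^2+\sigma^2H(F,\varepsilon)\big\}.$$
It has the order of the minimax risk for the usual nonparametric classes; see Section 3.1.

Plain least squares over $F$ need not attain $\rho$. When $H(F,\varepsilon)\asymp\varepsilon^{-p}$ with $p>2$, its risk can be $n^{-1/p}$ while $\rho\asymp n^{-2/(2+p)}$, as Birgé and Massart [2] discovered. Chatterjee [4] characterized the risk over convex sets and gave a convex example of suboptimality. A polynomial gap occurs even in convex regression, in dimension five and higher [9], and the cause is bias [10].

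The general remedies are not of the form (1). Searches over nets and trees of nets are nonconvex [14, 15]. The Q-aggregation method [5] solves a convex program in the weights, but its penalty is nonconvex in $f$ and the estimator is not nonexpansive. Optimal convex penalties are known for special classes, such as quadratically convex orthosymmetric sets [8] and $\ell_p$-balls [7]. When the entropy is a pure power with $p\ne2$, Dudley's bound shows that the convex hull of a net is an adequate sieve. That argument fails at $p=2$ and for irregular entropies.

### 1.2 Contributions

We prove three results.

(i) Every bounded convex class admits a polyhedral convex penalty with risk at most $C\rho(F,\sigma)$. The constant is universal.

(ii) Least squares over the convex hull of a net loses at most one logarithmic factor. For some classes, every convex sieve contained in the class loses this factor. As a by-product, we determine the sharp order in a problem of Milman and Szarek [13].

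(iii) For $p>2$, no estimator with subexponentially many calls to a least-squares oracle improves on the worst-case rate $n^{-1/p}$.

The main step toward (i) is a new inequality for stationary Markov chains driven by Gaussian noise. Its proof isolates a linear term with the Ornstein–Uhlenbeck semigroup, a device familiar from the theory of K-convexity [16]. The repeated use of midpoints in (ii) is familiar from the study of approximately convex sets [6]. The example in (ii) is built on a tree operator of Lifshits [12], to whom its entropy bound is due. The hidden spike in (iii) adapts a standard argument on computing diameters [3].

The results concern least squares with fixed design and known $\sigma$. The benchmark is global entropy. For nearly parametric classes it can exceed the minimax risk by a logarithmic factor, and we do not show that convex penalties always close this remaining gap.

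Section 2 gives motivation, Section 3 treats penalties, Section 4 sieves, and Section 5 computation. Proofs are in Section 6. Throughout, $C$ denotes a universal constant that may change between occurrences, $\mathbb B$ is the closed unit ball, and $\|U\|=(\mathbb E|U|^2)^{1/2}$ for a random vector $U$.

## 2 Motivation and Examples

### 2.1 Role of the Penalty

An informal example shows the difficulty. Take a thin cone with apex $0$, height $\tau$, and a high-dimensional base of radius $r$. The cross-section at relative height $s$ can fit noise worth about $s\sigma r\sqrt N$. When $f^0=0$ and $\tau^2\le\sigma r\sqrt N$, least squares therefore drifts toward the base. Its squared error is about $\tau^2$, although fitting only the height would give $\sigma^2+r^2$. The linear penalty $s\sigma r\sqrt N$ cancels the advantage of the base.

In a general class, the capacity to fit noise varies from place to place and across scales. We need a single convex function that offsets it everywhere and creates little bias of its own.

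### 2.2 Example Formulation and Result

Given $\kappa\ge0$, $\alpha\in\mathbb R$, sets $A,D\subset[0,1]^d$, and functions $a,b$, let
$$F=\big\{f:[0,1]^d\to[0,1]\ \big|\ f\text{ is }\kappa\text{-Lipschitz},\ a\le f\le b,\ A\subset\operatorname{argmax}f,\ f\ge\alpha\text{ on }D\big\}.$$
Any further convex constraints may be added.

**2.1 Proposition** (rich class of regression functions). *Suppose that $F$ is nonempty. For every design, there is a convex penalty such that $\hat f\in F$ and*
$$\sup_{f^0\in F}\mathbb E|\hat f-f^0|^2\le C\rho(F,n^{-1/2})\le C_{d,\kappa}\,n^{-2/(2+d)}.$$

The first bound captures any reduction in entropy that the constraints provide. For plain least squares, the standard entropy bound gives only $n^{-1/d}$ when $d\ge3$.

## 3 Existence of an Optimal Penalty

### 3.1 Main Result

We call $T\subset\mathbb R^N$ an *$(\varepsilon,k)$-net*, with $\varepsilon>0$ and $k\ge1$, if it has at most $e^k$ points and every point of its convex hull lies within $\varepsilon$ of $T$. The centers of an $\varepsilon$-cover of a convex class form such a net.

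Let $\Delta$ be the set of probability vectors on $T$, and put $f_\lambda=\sum_t\lambda_t t$. A vector of *prices* $c\in\mathbb R^T$ defines the polyhedral convex penalty
$$\pi_c(f)=\min\{\langle c,\lambda\rangle\mid\lambda\in\Delta,\ f_\lambda=f\},$$
which is $\infty$ outside $\operatorname{conv}T$. Let $\hat f_c$ be the corresponding estimator (1). For $t\in T$, set
$$\Psi_t(c)=c_t+\mathbb E\max_{\lambda\in\Delta}\Big\{\sigma\langle f_\lambda-t,\xi\rangle-\tfrac12|f_\lambda-t|^2-\langle c,\lambda\rangle\Big\}.$$

**3.1 Proposition** (risk certificate). *For all $c\in\mathbb R^T$, $t\in T$ and $f^0\in\mathbb R^N$,*
$$\mathbb E|\hat f_c-f^0|^2\le|t-f^0|^2+2\Psi_t(c).$$

**3.2 Theorem** (optimal convex penalty). *For every $(\varepsilon,k)$-net $T$ and $\sigma>0$, there are prices $c$ with $\max_t\Psi_t(c)\le C(\sigma\varepsilon\sqrt k+\sigma^2k)$. Consequently, for every $f^0\in\mathbb R^N$,*
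$$\mathbb E|\hat f_c-f^0|^2\le\min_{t\in T}|t-f^0|^2+C\big(\sigma\varepsilon\sqrt k+\sigma^2k\big).$$

**3.3 Corollary** (Le Cam's rate for every convex class). *If $F\subset\mathbb R^N$ is nonempty, bounded and convex, then there is a polyhedral convex penalty with domain in $F$ such that, for every $f^0\in\mathbb R^N$,*
$$\mathbb E|\hat f-f^0|^2\le2\operatorname{dist}(f^0,F)^2+C\rho(F,\sigma).$$

The estimator is minimax optimal under the richness condition of Yang and Barron [19]. Specifically, suppose that for some $\varepsilon>0$ and $a\in(0,1)$,
$$H(F,\varepsilon)\le\varepsilon^2/\sigma^2,\qquad H(F,a\varepsilon)\ge4\varepsilon^2/\sigma^2+2 .$$
Then $\rho(F,\sigma)\le2\varepsilon^2$. Their covering argument bounds the mutual information by $3\varepsilon^2/(2\sigma^2)$ under every prior on $F$. Fano's inequality then shows that the minimax risk is at least $a^2\varepsilon^2/8$.

The proof of Proposition 3.1 bounds the loss by a convex function of $\xi$. The upper bounds of this section therefore hold for any noise dominated by $N(0,I)$ in the convex order. By [20], this includes every centered 1-sub-Gaussian vector, after $\sigma$ is multiplied by a universal constant.

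### 3.2 Stationary Triples

Duality turns the search for prices into a question about Markov chains. Think of a chain on $T$ that sees fresh noise at each step and tries to move along it. Good prices exist if no stationary chain can do so profitably.

Fix $k\ge1$. A set $L\subset\mathbb R^N$ is *admissible* if it is compact, convex, symmetric about $0$, and covered by at most $e^k$ unit balls centered in $L$. Random vectors $(\theta,\xi,\theta')$ form a *stationary triple in $L$* if

- $\xi\sim N(0,I)$ is independent of $\theta$, and
- $\theta$ and $\theta'$ have the same distribution, supported on at most $e^k$ points of $L$.

The *gain* of the triple is $\mathbb E\langle\theta',\xi\rangle$. Its *drift* is $\|\mathbb E[\theta'-\theta\mid\theta,\xi]\|$.

**3.4 Theorem** (stationary inequality). *There is a universal constant $C_0$ such that every stationary triple in an admissible set satisfies*
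$$\text{gain}\le C_0\sqrt k\,(1+\text{drift}).$$

The drift involves only the conditional mean, so the step $\theta'-\theta$ itself may be very long. The proof is by amplification. Taking $M$ steps at once multiplies the gain by about $\sqrt M$ and the drift by at most $M$. Smoothing the noise at level $\eta$ multiplies the gain by $\eta$ and the nonlinear part of the drift by $\eta^3$. The linear part is controlled by entropy once a subspace is removed. Thus the gain can be doubled, at an additive cost $C\sqrt k$, while the drift stays bounded.

## 4 Convex Sieves

With zero prices, $\hat f_0$ is least squares over the sieve $\operatorname{conv}T$.

**4.1 Theorem** (sharp cost of omitting the penalty).

*(i) For every $(\varepsilon,k)$-net $T$ and $f^0\in\mathbb R^N$,*
$$\mathbb E|\hat f_0-f^0|^2\le\min_{t\in T}|t-f^0|^2+C\big(\sigma\varepsilon\sqrt k\,\log(2k)+\sigma^2k\big).$$

*(ii) For every sufficiently large integer $h$ and $\sigma=1/h$, there is a polytope $F$ with $H(F,\delta)\le C/\delta^2$ for all $\delta>0$, and hence $\rho(F,\sigma)\le C\sigma$, with the following property. Least squares over any nonempty closed convex subset of $F$ has maximal risk over $F$ at least $C^{-1}\sigma\log(1/\sigma)$.*

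In (ii), the choice $\varepsilon^2=\sigma$ and $k\asymp1/\sigma$ makes the bound in (i) match the lower bound. The dimension of the example is exponential in $h$, so it belongs to the sequence model.

Write $w(K)=\mathbb E\sup_{x\in K}\langle x,\xi\rangle$ for the Gaussian width. In work on the duality of metric entropy, Milman and Szarek [13] considered convex hulls $K$ of at most $e^k$ points that can be covered by $e^k$ unit balls. They bounded $w(K\cap\mathbb B)$ by $\sqrt k$ times a power of $\log k$. The mean-width form of their conjectured *geometric lemma* asserts that no logarithm is needed.

**4.2 Corollary** (sharp geometric lemma). *Every such $K$ that meets $\mathbb B$ satisfies $w(K\cap\mathbb B)\le C\sqrt k\log(2k)$. For arbitrarily large $k$, there is such a $K$ with $w(K\cap\mathbb B)\ge C^{-1}\sqrt k\log k$.*

## 5 Estimation Algorithm

The estimator of Corollary 3.3 is obtained as follows.

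**Step 0.** Choose $\varepsilon$ nearly optimal in $\rho(F,\sigma)$, and a smallest $\varepsilon$-cover of $F$ with centers $T\subset F$.

**Step 1.** Find $c$ that minimizes the convex function $\max_t\Psi_t(c)$ to within $\rho(F,\sigma)$.

**Step 2.** Minimize $\frac12|Y-f_\lambda|^2+\langle c,\lambda\rangle$ over $\lambda\in\Delta$, and return $f_\lambda$.

Only Step 2 uses the responses. The algorithm is not efficient, since $T$ is exponentially large in the entropy. Shrotriya and Neykov [18] ask, in the density setting, whether a tractable estimator can be minimax over general convex classes. We answer the Gaussian black-box version of this question.

A *black-box estimator with $Q$ queries* knows $\sigma$ and observes $Y$. It learns about $F$ only by evaluating the projection onto $F$ at $Q$ adaptively chosen points. It may randomize, and its other computations are unrestricted. Plain least squares uses one query.

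**5.1 Theorem** (black-box barrier). *For $p>2$ there are constants $A_p,C_p$ such that the following hold for all large $n$, with $N=n$ and $\sigma=n^{-1/2}$. Let $\mathcal C_p$ consist of the nonempty compact convex sets $F\subset\mathbb R^n$ with $H(F,\delta)\le A_p\delta^{-p}$ for all $\delta>0$.*

*(i) On each $F\in\mathcal C_p$, a convex penalty attains risk at most $C_pn^{-2/(2+p)}$, and plain least squares attains risk at most $C_pn^{-1/p}$.*

*(ii) If $Q+1\le\exp(n^{1-1/p}/4)$, then every black-box estimator with $Q$ queries has risk at least $n^{-1/p}/8$ for some $F\in\mathcal C_p$ and $f^0\in F$.*

In this worst-case sense, the Birgé–Massart rate is optimal for general-purpose algorithms. The theorem does not exclude fast algorithms that exploit an explicit description of the constraints.

## 6 Appendix: Intermediate Results and Proofs

We start with a standard estimate.

**6.1 Lemma** (information bound). *Let $G$ be a finite or infinite sequence of independent standard normal variables. Let $W$, defined on the same probability space, take at most $e^k$ values. Then $\|\mathbb E[G\mid W]\|\le\sqrt{2k}$. In particular, $|\mathbb E\langle U,G\rangle|\le\sqrt{2k}\,\|U\|$ whenever $U$ is a function of $W$.*

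**Proof.** For an event $E$ and a finitely supported vector $u$, Jensen's inequality gives
$$\mathbb P(E)\exp\langle u,\mathbb E[G\mid E]\rangle\le e^{|u|^2/2}.$$
Optimizing over $u$ yields $|\mathbb E[G\mid E]|^2\le2\log(1/\mathbb P(E))$. Average over the events $\{W=w\}$, and use that the entropy of $W$ is at most $k$. ∎

**Proof of Theorem 3.4.** Fix $N$, $k$ and $D>0$. Let $g^*$ be the supremum of the gains of stationary triples with drift at most $10$ in admissible sets contained in $D\mathbb B$. By Lemma 6.1, $0\le g^*\le D\sqrt{2k}$.

Take such a triple, in a set $L$, with gain $g$. We construct another one with gain at least $2g-C\sqrt k$. The constants are
$$M=6400,\qquad r=10M,\qquad \eta=1/40,\qquad m=r^2/2.$$
They satisfy $\eta\sqrt M=2$ and $\eta^3r=1$.

*Step 0: the associated chain.* A stationary triple $(\theta,\xi,\theta')$ defines a stationary process $(\theta_i,\zeta_i)_{i\in\mathbb Z}$ as follows. Given the past
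$$\mathcal P_i=\sigma(\theta_j,\ j\le i;\ \zeta_j,\ j<i),$$
draw $\zeta_i\sim N(0,I)$. Then draw $\theta_{i+1}$ from the conditional distribution of $\theta'$ given $(\theta,\xi)=(\theta_i,\zeta_i)$.

The $\zeta_i$ are iid, and $(\zeta_j)_{j\ge i}$ is independent of $\mathcal P_i$. With $v_i=\mathbb E[\theta_{i+1}-\theta_i\mid\theta_i,\zeta_i]$, we have
$$\mathbb E\big[\theta_{i+1}-\theta_i\mid\mathcal P_i,(\zeta_j)_{j\ge i}\big]=v_i.\tag{2}$$

*Step 1: longer steps.* Put $G=M^{-1/2}\sum_{i=0}^{M-1}\zeta_i$. Then $(\theta_0,G,\theta_M)$ is a stationary triple in $L$. By (2), its drift is at most $10M=r$.

The vector $b_i=\mathbb E[\theta_{i+1}-\theta_i\mid\mathcal P_i]$ is a function of $\theta_i$, and $\|b_i\|\le10$. The gain $g_1$ of the new triple satisfies
$$\sqrt M\,g_1=\sum_{i=0}^{M-1}\mathbb E\Big\langle\theta_{i+1}-\theta_i,\sum_{j=0}^{M-1}\zeta_j\Big\rangle=Mg+\sum_{i=0}^{M-1}\mathbb E\Big\langle b_i,\sum_{j=0}^{i-1}\zeta_j\Big\rangle .$$
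By Lemma 6.1, each term in the last sum is at least $-10\sqrt{2kM}$. Hence
$$g_1\ge\sqrt M\,g-r\sqrt{2k}.\tag{3}$$

*Step 2: smoothing.* From now on, $(\theta_i,\zeta_i)$ is the chain associated with the triple from Step 1, and $v=v_0$. Thus $\|v\|\le r$. Let $\zeta=(\zeta_i)_{i\in\mathbb Z}$, and expand in Wiener chaoses:
$$\mathbb E[v\mid\zeta]=\sum_{j\ge0}\varphi_j(\zeta).$$
Since $v$ is independent of $(\zeta_i)_{i>0}$, the linear term is
$$\varphi_1(\zeta)=J\zeta_0+K\zeta_-,\qquad \zeta_-=(\zeta_i)_{i<0}.$$
Here $J=\mathbb E[\theta_1\zeta_0^\top]$ has trace $g_1$. The operator $A=(J,K)$ has Hilbert–Schmidt norm at most $r$.

For a sign $s\in\{-1,1\}$, adjoin to the chain the sequence
$$\xi=s\eta\zeta+\sqrt{1-\eta^2}\,\zeta',$$
where $\zeta'$ is a copy of $\zeta$ independent of the chain. For either sign, $\xi=(\xi_i)$ is an iid standard Gaussian sequence.

Now start from one such sequence $\xi$. Draw $2m$ chains $(\theta^a,\zeta^a)$, conditionally independent given $\xi$, with $m$ of them coupled to $\xi$ through each sign. Let $s_a$ be the sign of chain $a$, and define
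$$Z_i=\frac1{2m}\sum_as_a\theta^a_i .$$
The process $(Z_i)$ is stationary. It takes values in $L$, because $L$ is convex and symmetric. It has three further properties.

First, for each $a$, the pair $(\theta_0^a,\xi_-)$ is independent of $(\xi_i)_{i\ge0}$. The conditional distribution of $\theta_0^a$ given $\xi$ therefore depends only on $\xi_-$. By conditional independence, the same holds for the tuple $(\theta_0^a)_a$. Hence
$$(Z_0,\xi_-)\text{ is independent of }\xi_0.\tag{4}$$

Second, $\mathbb E[\xi_0\mid\theta^a,\zeta^a]=s_a\eta\zeta_0^a$, so
$$\mathbb E[Z_1\xi_0^\top]=\eta J.\tag{5}$$

Third, let $\mathcal H$ be generated by $\xi$ and all $(\theta_0^a,\zeta^a)$, and let $v^a$ be the copy of $v$ in chain $a$. By (2) and conditional independence,
$$\mathbb E[Z_1-Z_0\mid\mathcal H]=u:=\frac1{2m}\sum_as_av^a .$$
The $v^a$ are independent given $\xi$, so $\|u-\mathbb E[u\mid\xi]\|\le r/\sqrt{2m}=1$. Mehler's formula gives
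$$\mathbb E[v^a\mid\xi]=\sum_j(s_a\eta)^j\varphi_j(\xi).$$
The even terms cancel in the signed average. The odd terms with $j\ge3$ have total norm at most $\eta^3r=1$. Consequently,
$$u=\eta J\xi_0+\eta K\xi_-+e_1+e_2,\qquad\|e_1\|,\|e_2\|\le1,\qquad\mathbb E[e_2\mid\xi]=0.\tag{6}$$

*Step 3: removing a subspace.* Let $d=\lceil2kr^2\rceil$. Let $P$ be the orthogonal projection that annihilates $d$ leading eigenvectors of $AA^\top$, with $P=0$ if $d\ge N$. Then
$$\|PA\|_{\rm op}\le r/\sqrt d\le1/\sqrt{2k}.\tag{7}$$
We claim that
$$\|\eta PJ\xi_0\|\le4.\tag{8}$$

The vector $W=\mathbb E[P(Z_1-Z_0)\mid\xi_0]$ takes values in $2PL$. There is thus a random vector $q$ with at most $e^k$ values and $|W-q|\le2$. By (6), $\|W-\eta PJ\xi_0\|\le1$, so $\|\eta PJ\xi_0-q\|\le3$.

Conditional expectation is the best approximation by functions of $q$. Therefore
$$\big\|\eta PJ\xi_0-\mathbb E[\eta PJ\xi_0\mid q]\big\|\le3.$$
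By (7) and Lemma 6.1, $\|\mathbb E[\eta PJ\xi_0\mid q]\|\le1$. This proves (8).

*Step 4: rounding.* The set $PL$ is admissible and contained in $D\mathbb B$. Fix a cover of it as in the definition of admissibility. Let $\tilde\theta_i$ be the center nearest to $PZ_i$, with ties broken by a fixed rule. By stationarity and (4), $(\tilde\theta_0,\xi_0,\tilde\theta_1)$ is a stationary triple in $PL$.

To bound its drift, note that $(\tilde\theta_0,\xi_0)$ is $\mathcal H$-measurable. The two rounding errors contribute at most $2$, and it remains to bound $\mathbb E[Pu\mid\tilde\theta_0,\xi_0]$. In (6), the first term contributes at most $4$ by (8), and $e_1,e_2$ contribute at most $1$ each. For the remaining term, (4), (7) and Lemma 6.1 give
$$\big\|\mathbb E[\eta PK\xi_-\mid\tilde\theta_0,\xi_0]\big\|=\eta\,\big\|PK\,\mathbb E[\xi_-\mid\tilde\theta_0]\big\|\le1 .$$
The drift is therefore at most $9$.

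To bound the gain, note that $\tilde\theta_1-PZ_1$ has length at most $1$ and takes at most $e^{2mk}$ values. Also $|\operatorname{tr}((I-P)J)|\le r\sqrt d$. By (5), Lemma 6.1 and (3),
$$\mathbb E\langle\tilde\theta_1,\xi_0\rangle\ge\eta\operatorname{tr}(PJ)-2\sqrt{mk}\ge\eta g_1-\eta r\sqrt d-2\sqrt{mk}\ge2g-C\sqrt k .$$

*Conclusion.* We have shown that $g^*\ge2g^*-C\sqrt k$. Since $g^*$ is finite, $g^*\le C\sqrt k$, and this bound is free of $N$ and $D$.

If a triple has drift $\gamma>10$, multiply $L$, $\theta$ and $\theta'$ by $10/\gamma$. Admissibility is preserved, so the original gain is at most $C\sqrt k\,\gamma/10$. ∎

**Proof of Proposition 3.1.** The objective in (1) is strongly convex with modulus one. Its value at $t$ thus exceeds its minimum by at least $\frac12|t-\hat f_c|^2$. Expanding the squares and using $\pi_c(t)\le c_t$, we obtain
$$|\hat f_c-f^0|^2\le|t-f^0|^2+2\Big(c_t+\sigma\langle\hat f_c-t,\xi\rangle-\tfrac12|\hat f_c-t|^2-\pi_c(\hat f_c)\Big).$$
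Bound the bracket by its maximum over $\operatorname{conv}T$, and take expectations. ∎

**Proof of Theorem 3.2.** A *policy* is a pair consisting of $\mu\in\Delta$ and a Borel map $\lambda:T\times\mathbb R^N\to\Delta$. Draw $\theta\sim\mu$ independently of $\xi$, and abbreviate $\lambda=\lambda(\theta,\xi)$. The *flow* of the policy is $\mathbb E\lambda-\mu$, and its *reward* is
$$\mathbb E\big[\sigma\langle f_\lambda-\theta,\xi\rangle-\tfrac12|f_\lambda-\theta|^2\big].$$
For $z\in\Delta-\Delta$, let $V(z)$ be the supremum of the rewards of policies with flow $z$. It is finite.

The function $V$ is concave. Indeed, given two policies and $\alpha\in(0,1)$, set
$$\mu=\alpha\mu^1+(1-\alpha)\mu^2,\qquad\lambda(t,\cdot)=\frac{\alpha\mu_t^1\lambda^1(t,\cdot)+(1-\alpha)\mu_t^2\lambda^2(t,\cdot)}{\mu_t}\quad(\mu_t>0).$$
The flow of this policy is the average of the two flows. Its reward is at least the average of the two rewards, because the integrand is concave in $\lambda$.

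Since $0$ lies in the relative interior of $\Delta-\Delta$, the function $V$ has a supergradient $c$ there:
$$V(z)\le V(0)+\langle c,z\rangle\qquad\text{for all }z\in\Delta-\Delta.$$
Apply this to the policy with $\mu$ concentrated at $t$ and $\lambda$ a Borel maximizer in the definition of $\Psi_t(c)$. The result is $\Psi_t(c)\le V(0)$ for every $t\in T$.

It remains to bound $V(0)$. Take a policy with zero flow, and draw $\theta'$ from $\lambda(\theta,\xi)$. Then $\theta'$ and $\theta$ have the same distribution. The set
$$L=(\operatorname{conv}T-\operatorname{conv}T)/(2\varepsilon)$$
is admissible with parameter $2k$. For a fixed $t_0\in T$, it contains $(\theta-t_0)/(2\varepsilon)$ and $(\theta'-t_0)/(2\varepsilon)$. With $\gamma=\|f_\lambda-\theta\|$, Theorem 3.4 bounds the reward by
$$\sigma C_0\sqrt{2k}\,(2\varepsilon+\gamma)-\tfrac12\gamma^2\le2C_0\sigma\varepsilon\sqrt{2k}+C_0^2\sigma^2k .$$
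This proves the first assertion. The second follows from Proposition 3.1. ∎

**Proof of Corollary 3.3.** The claim is trivial if $F$ is a singleton. Otherwise $\rho(F,\sigma)>0$, and we choose $\varepsilon$ with $\varepsilon^2+\sigma^2H(F,\varepsilon)\le2\rho(F,\sigma)$. Let $T$ consist of the centers of a smallest $\varepsilon$-cover. Then
$$\min_t|t-f^0|^2\le2\operatorname{dist}(f^0,F)^2+2\varepsilon^2.$$
If $T$ is a singleton, use its indicator function as the penalty. Otherwise apply Theorem 3.2 with $k=\max\{1,H(F,\varepsilon)\}\le2H(F,\varepsilon)$. ∎

**Proof of Proposition 2.1.** All the constraints are convex. The standard entropy bound for bounded Lipschitz functions gives $H(F,\varepsilon)\le C_{d,\kappa}\varepsilon^{-d}$ for every design. Apply Corollary 3.3, and represent each point of $T$ by a function in $F$. ∎

The next two lemmas underlie Section 4.

**6.2 Lemma** (repeated midpoints). *If $T$ is an $(\varepsilon,k)$-net and $t\in T$, there is a random variable $Z\ge0$ with $\mathbb EZ^2\le Ck$ such that*
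$$\langle f-t,\xi\rangle\le Z\big(|f-t|+C\varepsilon\log(2k)\big)\qquad\text{for all }f\in\operatorname{conv}T.$$

**Proof.** By scaling, take $\varepsilon=1$. We first reduce the diameter.

Let $d=\lceil k\rceil$. Choose $t_0,\dots,t_d\in T$ successively, each as far as possible from the affine hull of its predecessors. The distances are nonincreasing; let $a$ be the last one. If $a>0$, these points span a $d$-dimensional simplex of volume at least $a^d/d!$. The simplex is covered by $e^k$ unit balls, so
$$a^d/d!\le e^k(2\pi e/d)^{d/2}.$$
Thus $a\le12\sqrt d$. Let $P$ be the orthogonal projection that annihilates $t_1-t_0,\dots,t_{d-1}-t_0$. Then $PT$ is a $(1,k)$-net of diameter at most $D=24\sqrt d$. Moreover,
$$\langle(I-P)(f-t),\xi\rangle\le|(I-P)\xi|\,|f-t|,\qquad\mathbb E|(I-P)\xi|^2\le d.$$
It therefore suffices to treat a net of diameter at most $D$.

Let $R$ map each point of $\operatorname{conv}T$ to a nearest point of $T$. Write $f=\mathbb E X_0$, where $X_0$ takes values in $T$. Here and below, expectations concern only auxiliary variables, with $\xi$ held fixed. Given $X_i$ and an independent copy $X_i'$, put
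$$X_{i+1}=R\big((X_i+X_i')/2\big).$$
Then $|\mathbb EX_{i+1}-\mathbb EX_i|\le1$. The quantities $s_i=\|X_i-\mathbb EX_i\|$ satisfy $s_0\le D$ and $s_{i+1}\le s_i/\sqrt2+1$. For $\ell=\lceil2\log_2D\rceil$ we get $s_\ell\le5$, and so
$$\mathbb E|X_\ell-t|\le|f-t|+\ell+5.$$

Let $S$ consist of the vectors $R((x+y)/2)-(x+y)/2$ for $x,y\in T$, and the vectors $(x-t)/|x-t|$ for $x\in T\setminus\{t\}$. It has at most $2e^{2k}$ elements, all in $\mathbb B$. Hence $Z=\max_{s\in S}|\langle s,\xi\rangle|$ has second moment at most $Ck$.

Each difference $\mathbb EX_{i+1}-\mathbb EX_i$ lies in $\operatorname{conv}S$. Telescoping gives
$$\langle f-t,\xi\rangle\le Z\big(\mathbb E|X_\ell-t|+\ell\big)\le Z\big(|f-t|+2\ell+5\big).$$
Since $\ell\le C\log(2k)$, the claim follows. ∎

Consider the binary tree of depth $h$. Write $|w|$ for the depth of a node $w$, and let $(e_w)$ be an orthonormal basis indexed by the non-root nodes. For each leaf $u$, put
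$$x_u=\sum_{w}e_w/|w|,$$
where the sum runs over the non-root nodes on the path to $u$. Let $\Lambda$ be the convex hull of the $2^h$ points $x_u$, and let $\bar x$ be their average.

**6.3 Lemma** (critical tree). *The following hold for large $h$.*

*(a) For every integer $j\ge1$, the set $\Lambda$ is covered by $4^{2j+1}$ balls of radius $\sqrt{3/j}$.*

*(b) $\big\|\max_u|\langle x_u,\xi\rangle|\big\|\le C\log h$.*

*(c) There are finitely many random leaves, depending on $\xi$, whose points $x_u$ have an average $X$ with $|X-\bar x|\le h^{-1/2}$ and $\mathbb E\langle X,\xi\rangle\ge\frac12\log h$. The number of these leaves is deterministic.*

**Proof.** (a) This is essentially in [12]. A point of $\Lambda$ has coordinates $\nu(w)/|w|$, where $\nu(w)$ is the mass below $w$ of a probability measure on the leaves.

The set $\mathcal T=\{w\mid\nu(w)\ge|w|/j\}$ is a rooted subtree. The depths of its terminal nodes sum to at most $j$, so it has at most $j$ non-root nodes. There are at most $4^{j+1}$ such subtrees.

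Let $w$ range over the nodes outside $\mathcal T$ whose parent is in $\mathcal T$. Their masses sum to at most one. The squared coordinates outside $\mathcal T$ thus sum to at most
$$\sum_w\nu(w)^2\sum_{l\ge|w|}l^{-2}\le\sum_w\nu(w)\,\frac{|w|}j\,\frac2{|w|}\le\frac2j .$$

On $\mathcal T$, replace $\nu(w)$ by $\lfloor j\nu(w)\rfloor/j$. This adds at most $1/j$ to the squared error. The integer $\lfloor j\nu(w)\rfloor$ is at least the sum of the corresponding integers over the children of $w$ in $\mathcal T$. The excesses determine all these integers, and they sum to $j$. There are therefore at most $\binom{2j}j\le4^j$ possibilities for each subtree.

(b) The part of $x_u$ at depths in $[2^i,2^{i+1})$ has squared length at most $2^{-i}$. It takes at most $2^{2^{i+1}}$ values as $u$ varies. The corresponding Gaussian maximum has $L^2$-norm at most $C$. Sum over the at most $1+\log_2h$ blocks.

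(c) Let $l_0=\lceil\log_2h\rceil$. From each node at depth $l_0$, descend to a leaf by always choosing the child with the larger coordinate of $\xi$. Let $X$ be the average of the resulting points $x_u$.

It agrees with $\bar x$ up to depth $l_0$. On each deeper level, $\bar x$ is the orthogonal projection of $X$ onto the constant vectors. Hence
$$|X-\bar x|^2\le2^{-l_0}\sum_{l>l_0}l^{-2}\le1/h.$$
The maximum of two independent standard normal variables has mean greater than $0.56$. Therefore, for large $h$,
$$\mathbb E\langle X,\xi\rangle\ge0.56\sum_{l=l_0+1}^h1/l\ge\tfrac12\log h.\qquad∎$$

**Proof of Theorem 4.1.** (i) By Lemma 6.2,
$$\Psi_t(0)\le\tfrac12\sigma^2\,\mathbb EZ^2+C\sigma\varepsilon\log(2k)\,\mathbb EZ.$$
Apply Proposition 3.1.

(ii) Add a coordinate with unit vector $e$, and put $\tau^2=(\log h)/(4h)$. Define
$$f_u=x_u-\bar x+\tau e,\qquad F=\operatorname{conv}\big(\{0\}\cup\{f_u\}_u\big).$$
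The points of $F$ have the form $s(x-\bar x+\tau e)$, with $s\in[0,1]$ and $x\in\Lambda$. The diameter of $F$ is bounded by a universal constant. Discretizing $s$ and using Lemma 6.3(a), we obtain $H(F,\delta)\le C/\delta^2$.

Let $F'\subset F$ be nonempty, closed and convex. Suppose that least squares over $F'$ has maximal risk $\beta^2$ over $F$, with $\beta\le\tau/4$. At $f^0=0$, the estimator $\hat f$ attains
$$\Gamma=\max_{f\in F'}\big\{\sigma\langle f,\xi\rangle-\tfrac12|f|^2\big\}.$$
We bound $\mathbb E\Gamma$ from both sides.

The parameter $s$ of $\hat f$ is at most $|\hat f|/\tau$. By Cauchy–Schwarz and Lemma 6.3(b),
$$\mathbb E\Gamma\le C\sigma(\beta/\tau)\log h=4C\beta\tau.\tag{9}$$

For the lower bound, let $y_u$ be the mean of the estimator when $f^0=f_u$. Then $y_u\in F'$ and $|y_u-f_u|\le\beta$. Let $y\in F'$ be the average of the $y_u$ over the random leaves of Lemma 6.3(c). Each of these leaves takes at most $2^h$ values, so Lemma 6.1 gives
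$$\mathbb E\langle y,\xi\rangle\ge\tfrac12\log h-\beta\sqrt{2h}.$$
Also $|y|\le\tau+h^{-1/2}+\beta$. For large $h$ we have $h^{-1/2}\le\tau/4$, and hence
$$\mathbb E\Gamma\ge2\tau^2-\beta\sqrt{2/h}-\tfrac12(3\tau/2)^2\ge\tau^2/2 .$$
Comparison with (9) yields $\beta\ge\tau/C$. This bound is also true when $\beta>\tau/4$. Since $\tau^2=\frac14\sigma\log(1/\sigma)$, the claim follows. ∎

**Proof of Corollary 4.2.** For the upper bound, let $T$ consist of the points generating $K$ and one point of $K$ from each covering ball that meets $K$. This is a $(2,k+1)$-net. Some $t\in T$ lies within $4$ of every point of $K\cap\mathbb B$. Apply Lemma 6.2 and take expectations.

For the lower bound, let $K=\sqrt{h/3}\,(\Lambda-\bar x)$ and $k=(2h+1)\log4$. Lemma 6.3(a), with $j=h$, verifies the hypotheses. By Lemma 6.3(c), the vector $\sqrt{h/3}\,(X-\bar x)$ lies in $K\cap\mathbb B$. Hence
$$w(K\cap\mathbb B)\ge\tfrac12\sqrt{h/3}\,\log h.\qquad∎$$

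**Proof of Theorem 5.1.** Put $r=n^{-1/p}$.

(i) The first claim follows from Corollary 3.3. Plain least squares satisfies $|\hat f-f^0|^2\le2\sigma\sup_{f\in F}\langle f-f^0,\xi\rangle$. By Dudley's bound, the expectation of the right-hand side is at most
$$C\sigma\Big(r\sqrt n+\int_r^\infty\sqrt{H(F,\delta)}\,d\delta\Big)\le C_p\,r .$$

(ii) Let $\ell=\sqrt{r/2}$. For a unit vector $v$, define
$$F_v=\operatorname{conv}\big(r\mathbb B\cup\{\ell v\}\big)\subset r\mathbb B+[0,\ell v].$$
At resolution $\delta$, the ball contributes entropy at most $n\log(1+Cr/\delta)$ when $\delta<Cr$, and none otherwise. The segment contributes at most $\log(1+C/\delta)$. Since $nr^p=1$ and the diameter is bounded, $F_v\in\mathcal C_p$ for a suitable $A_p$.

The projections of a point $y$ onto $F_v$ and onto $r\mathbb B$ coincide if $|y|\le r$. They also coincide if
$$\langle v,y/|y|\rangle\le r/\ell=\sqrt{2r}.\tag{10}$$

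Let $v$ be uniform on the sphere, and let $f^0=\ell v$. Run the estimator on $Y$, but answer its queries with projections onto $r\mathbb B$. Let $E$ be the event that some nonzero query, or the output if it is nonzero, violates (10).

If $Y$ were pure noise, the queries and the output would be independent of $v$. The spherical cap bound would then give $E$ probability at most $(Q+1)e^{-nr}$. The likelihood ratio of the actual model to the pure-noise model has second moment $\exp(\ell^2/\sigma^2)=e^{nr/2}$. By Cauchy–Schwarz, for large $n$,
$$\mathbb P(E)\le\sqrt{Q+1}\;e^{-nr/4}\le e^{-nr/8}\le1/2.$$

Outside $E$, this run coincides with the run that uses the true projections onto $F_v$. Its output is zero or satisfies (10), so
$$|\hat f-\ell v|^2\ge\ell^2(1-2r)\ge r/4$$
for large $n$. The risk averaged over $v$ is thus at least $r/8$, and some $v$ attains this bound. ∎
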